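# The densest packings of regular polygons with many sides

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hales and Kusner determined the densest packing of the plane by congruent regular pentagons. We extend their theorem to regular $n$-gons for every odd $n>10^5$. The optimal density is given by an explicit formula, and exactly one periodic packing attains it. The packing problem is thus solved for all but finitely many regular polygons. The proof is by hand. We also strengthen uniqueness among periodic packings to stability among all packings, both for these polygons and for the pentagon.

## 1. Introduction

Polygons in a packing may be rotated independently. Upper and lower densities are measured in discs centred at the origin.

**Previous results.** For even $n$, a theorem of L. Fejes Tóth [3] shows that some lattice packing of regular $n$-gons is optimal. Triangles tile the plane. For odd $n\ge5$, the natural candidates are the double-lattice packings of G. and W. Kuperberg [6], which consist of the translates of $P$ and of a point reflection of $P$ by a common lattice.

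Hales and Kusner [4] proved, with computer assistance, that the optimal density for $n=5$ is $(5-\sqrt5)/3$. They also showed that the double-lattice "ice-ray" $\mathcal D_5$ is the only periodic packing attaining it.

To my knowledge, the optimal density was not known for any odd $n\ge7$. Kallus and Kusner [5] proved local optimality of the best double lattice for convex polygons, apart from degenerate cases. Numerical searches appear in [2, 7].

**New results.** Let $n$ be odd, and put $a=\pi/n$ and $L=1+\sec a$. Let $j$ be the odd integer nearest to $n/3$. Let $k_-\le k_+$ be the even integers nearest to $n/3$; they coincide unless $3\mid n$. Define
$$F_k(h)=\frac{4-(2-L\cos ja-h\sin ja)(2-L\cos ka+h\sin ka)}{2\sin((j+k)a)},$$
$$A_n=\min_{h\in\mathbb R}\bigl(F_{k_-}(h)+F_{k_+}(-h)\bigr),\qquad \delta_n=\frac{n\tan a}{A_n}.$$
The function being minimized is a strictly convex quadratic. If $3\nmid n$, its minimum is at $h=0$.

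**Theorem 1.** *Let $n>10^5$ be odd. Every packing of congruent regular $n$-gons has upper density at most $\delta_n$. A double-lattice packing $\mathcal D_n$ attains this density, and up to congruence it is the only periodic packing that does. Moreover,*
$$\delta_n=\frac{\pi}{\sqrt{12}}\cdot\begin{cases}1-\dfrac{\pi^2}{54n^2}+O(n^{-3}),&3\nmid n,\\[2mm] 1-\dfrac{\pi^2}{18n^2}+O(n^{-3}),&3\mid n.\end{cases}$$

Call a point $z$ *$(\rho,\tau)$-regular* for a packing if there is a congruent copy of $\mathcal D_n$ with the following property. Every polygon of either packing that comes within distance $\rho$ of $z$ is at Hausdorff distance less than $\tau$ from a polygon of the other packing.

**Theorem 2.** *Let $n=5$, or let $n>10^5$ be odd.*

*(a) A translation-invariant random packing that covers the origin with probability $\delta_n$ is almost surely congruent to $\mathcal D_n$.*

*(b) For all $\rho,\tau>0$ there is $\zeta>0$ such that, in every packing of lower density at least $\delta_n-\zeta$, the points that are not $(\rho,\tau)$-regular have upper density at most $\tau$.*

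Theorem 1 is the main result. The odd $n$ with $7\le n<10^5$, including the heptagon, are not settled here, and the threshold has not been optimized. The formula does give $\delta_5=(5-\sqrt5)/3$, as well as the numerical records $0.89269$, $0.90103$, $0.90766$ for $n=7,9,11$ listed in [7].

**Method.** We use the framework of Delaunay triangles, clusters and dimers from [4], with cancelling correction terms as in [4, 5]. The new ingredient is a piecewise quadratic problem for the orientations of the polygons, which arises as $n\to\infty$. We solve it exactly in Section 3, with enough margin to deduce exact optimality for finite $n$. The formulation of uniqueness through invariant measures follows [1]. Only the case $n=5$ of Theorem 2 depends on the results of [4].

All polygons have inradius $1$, hence circumradius $\sec a$ and area $n\tan a$. In Sections 2–5, $n>10^5$ is odd, and we put
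$$\kappa=\frac{a^2}{2\sqrt3},\qquad \epsilon=19a<0.0006.$$
Lipschitz constants refer to the $\ell^1$ norm $|\cdot|_1$. We write $\|x\|$ for the distance from $x$ to $2\mathbb Z$.

## 2. Phases

Put $\sigma=-1$ if $n\equiv5\pmod 6$, and $\sigma=1$ otherwise. Put $s=1$ if $3\mid n$, and $s=1/3$ otherwise. Then $\sigma n/3\equiv s\pmod2$.

Consider a polygon with centre $p$. Its *phase* towards a point $q$ is the class $\alpha\in\mathbb R/2\mathbb Z$ such that rotating $q-p$ through the angle $\sigma a\alpha$ gives an outer edge normal. Orientation-preserving isometries preserve phases, and reflections negate them.

### Pairs

For phases $\alpha,\beta$, put
$$\lambda=1-\|\alpha-\beta\|,\qquad \theta=\min(\|\alpha\|,\|\beta\|),\qquad H=1+\frac{\cos a\lambda}{\cos a},$$
$$c_n(\alpha,\beta)=\frac1{2a^2}\Bigl(\frac{H^2}{\cos^2a\theta}-4\Bigr)\ge0,\qquad c(\alpha,\beta)=1-\lambda^2+2\theta^2 .$$
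For representatives $\alpha,\beta\in[-1,1]$, put $m=|\alpha-\beta|$ and $\omega=1-\max(|\alpha|,|\beta|)$. Then
$$c=m(2-m)+2\theta^2=\alpha^2+\beta^2+2m\omega. \tag{1}$$
The second equality follows from $2\theta^2=\alpha^2+\beta^2-m|\alpha+\beta|$ and $m+|\alpha+\beta|=2(1-\omega)$.

**Lemma 3.** *Let two polygons have centres at distance $d$ and phases $\alpha,\beta$ towards each other's centres. Their interiors are disjoint if and only if $d\cos a\theta\ge H$, that is, $d^2\ge4+2a^2c_n(\alpha,\beta)$.*

*The function $c$ is $2$-Lipschitz. The remainder $r=c_n-c$ is $12a^2$-Lipschitz and satisfies $|r|\le12a^2$.*

*Proof.* Write the polygons as $p+P$ and $q+Q$. They overlap exactly when $q-p$ is interior to $P+(-Q)$. The edge normals of this Minkowski sum are those of $P$ and of $-Q$. They make the angles $\sigma a(\alpha+2\mathbb Z)$ and $\sigma a(\beta+2\mathbb Z)$ with $q-p$. In each of these directions, one summand has support value $1$ and the other has support value $\cos a\lambda/\cos a$. This proves the first claim.

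If $|\alpha|>|\beta|$, then $|\partial_\alpha c|=|2-2m|\le2$. If $|\alpha|<|\beta|$, we may assume $\beta>0$, and then $\partial_\alpha c=2(\alpha+\beta-1)\in[-2,2]$. By symmetry and continuity, $c$ is $2$-Lipschitz.

Finally,
$$\partial_\lambda c_n=-\frac{H\sin a\lambda}{a\cos a\cos^2a\theta},\qquad \partial_\theta c_n=\frac{H^2\tan a\theta}{a\cos^2a\theta}.$$
On $[0,1]^2$ these equal $-2\lambda$ and $4\theta$ with relative error at most $2a^2$. Thus $|\partial_\lambda r|\le4a^2$ and $|\partial_\theta r|\le8a^2$. Since $r=0$ at $(\lambda,\theta)=(1,0)$, the bounds on $r$ follow. ∎

### Triangles

A *triangle* $T$ always comes with three non-overlapping polygons centred at its vertices. Label the vertices $p_0,p_1,p_2$ counterclockwise, with indices modulo 3, and let $\gamma_i$ be the angle at $p_i$.

Side $i$ joins $p_i$ to $p_{i+1}$. It has length $d_i$, phase $\alpha_i$ at $p_i$, and phase $\beta_i$ at $p_{i+1}$. Define $\xi_i\ge0$, $\eta_i$ and $S$ by
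$$d_i^2=4+2a^2\xi_i,\qquad \gamma_i=\frac\pi3+\sigma a\eta_i,\qquad \operatorname{area}T=\sqrt3+\kappa S.$$
The definition of phase gives
$$\alpha_i\equiv\beta_{i-1}+s+\eta_i\pmod 2,\qquad \eta_0+\eta_1+\eta_2=0. \tag{2}$$

**Lemma 4.** *On $\Delta=\{\xi\ge0:|\xi|_1\le7\}$, the function $S-|\xi|_1$ is $5a^2$-Lipschitz and the map $\xi\mapsto\eta$ is $0.6a$-Lipschitz. Both vanish at $\xi=0$.*

*Proof.* These triangles are acute. With $X=|\xi|_1$, Heron's formula gives
$$(\operatorname{area}T)^2=3+a^2X+\frac{a^4}4\Bigl(X^2-2\sum\xi_i^2\Bigr),\qquad \frac{\partial S}{\partial\xi_i}=\frac{\sqrt3}{\operatorname{area}T}\Bigl(1+\frac{a^2}2(X-2\xi_i)\Bigr).$$
Hence $\sqrt3\le\operatorname{area}T\le\sqrt3(1+1.2a^2)$ and $|\partial S/\partial\xi_i-1|\le5a^2$.

Increasing $\xi_i$ increases the opposite angle at the rate $a^2/(2\operatorname{area}T)$ and decreases both other angles. So $|\partial\eta/\partial\xi_i|_1=a/\operatorname{area}T<0.6a$. ∎

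## 3. The limit problem

We first define a correction function $\Phi$. If $s=1$, let $\Phi=0$. If $s=1/3$, let $\Phi$ be the continuous, odd, $2$-periodic function that is linear on each interval $I_l=[\frac l3-\frac16,\frac l3+\frac16]$, with slopes
$$\tfrac19(16,\,10,\,-8,\,-20,\,-8,\,10)\qquad\text{for } l=0,\dots,5.$$
In both cases $|\Phi|\le2/3$.

For a phase vector $\psi=(\alpha_0,\beta_0;\alpha_1,\beta_1;\alpha_2,\beta_2)$, put
$$G(\psi)=\sum_i\bigl(c(\alpha_i,\beta_i)+\Phi(\alpha_i)-\Phi(\beta_i)\bigr).$$
This function is $4.3$-Lipschitz. It is invariant under cyclic relabelling and under the map $(\alpha_i,\beta_i)\mapsto(-\beta_{-i},-\alpha_{-i})$, which corresponds to reflecting the triangle. We call compositions of these maps *symmetries*.

Call $\psi$ *ideal* if it satisfies (2) with $\eta=0$. Symmetries preserve this property. Since $3s\equiv1\pmod 2$, the ideal vectors are
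$$\Pi(t,u,v)=(1+t+u+v,\ t;\ \ t+s,\ t+s+u;\ \ t+2s+u,\ t+2s+u+v).$$
Set
$$C=\tfrac{19}9,\quad Z=\{0\}\quad\text{if } s=\tfrac13;\qquad\qquad C=\tfrac73,\quad Z=\{-\tfrac13,\tfrac13\}\quad\text{if } s=1.$$

**Proposition 5.**

*(a) If $t$, $t+u$ and $t+u+v$ are within $0.06$ of $t_0\in Z$, then*
$$G(\Pi(t,u,v))\ge C+6(t-t_0)^2+\tfrac1{10}(|u|+|v|),$$
*with equality when $u=v=0$.*

*(b) Let $\psi$ be ideal with $G(\psi)<C+0.005$. Then, for some $t_0\in Z$ and after a symmetry, each entry of $\psi$ is within $0.05$ of the corresponding entry of $\Pi(t_0,0,0)$.*

### Proof for $s=1/3$

Let $e(x)$ be the distance from $x$ to $\frac13\mathbb Z$, and put
$$f(x)=\|x\|^2-e(x)^2-2\bigl(\|x\|-\tfrac56\bigr)_+ .$$
This function is continuous and is linear on each $I_l$, with slopes $\frac19(0,6,12,0,-12,-6)$. Therefore $f+\Phi$ and $f-\Phi$ have the slopes
$$\tfrac19(16,16,4,-20,-20,4)\qquad\text{and}\qquad\tfrac19(-16,-4,20,20,-4,-16).$$
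It follows that $(f+\Phi)(x+\frac13)+(f-\Phi)(x)$ is constant. Its value at $x=-\frac16$ is $2\Phi(\frac16)=\frac{16}{27}$.

Apply this identity at the three vertices of an ideal vector, and use (1). We obtain
$$G=\frac{16}9+\sum_x e(x)^2+2K,\qquad K=\sum_x\bigl(\|x\|-\tfrac56\bigr)_++\sum_i m_i\omega_i, \tag{3}$$
where $x$ runs over the six phases.

Since $\sum(\alpha_i-\beta_i)\equiv1\pmod2$, we have $\sum m_i\ge1$. Let $\omega=\min\omega_i$. Some phase has $\|x\|=1-\omega$, so
$$K\ge(\tfrac16-\omega)_++\omega\ge\tfrac16 .$$
In particular $G\ge19/9$.

(a) Only $\alpha_0$ contributes to the first sum in $K$, and it contributes $\frac16-\omega_0$. Also $m_1=|u|$, $m_2=|v|$ and $m_0\ge1-|u|-|v|$. Hence
$$K\ge\tfrac16+|u|(\omega_1-\omega_0)+|v|(\omega_2-\omega_0)\ge\tfrac16+(\tfrac23-0.12)|u|+(\tfrac13-0.12)|v|.$$
Moreover,
$$\sum_x e(x)^2=2\bigl(t^2+(t+u)^2+(t+u+v)^2\bigr)\ge6t^2-0.48|u|-0.24|v|.$$
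Both bounds are equalities when $u=v=0$. Substituting them into (3) proves (a).

(b) By (3), $K<0.17$. The two phases at a vertex have the same value of $e$, so $2e(x)^2<0.005$, that is, $e(x)<0.05$ for every phase. Round all phases to $\frac13\mathbb Z$. The resulting vector is ideal.

If no phase rounds to $1$ modulo 2, then $K\ge\omega>0.28$, which is impossible. Each phase that rounds to $1$ contributes more than $0.116$ to the first sum in $K$. So there is exactly one such phase, and after a symmetry it is $\alpha_0$.

If the two phases on side $i=1$ or $i=2$ rounded to different values, then $m_i\omega_i>0.23\cdot0.28$, giving $K>0.18$. Therefore the rounded vector is $\Pi(0,0,0)$. ∎

### Proof for $s=1$

In this case, negating all phases preserves both $G$ and ideality, and it exchanges the two vectors $\Pi(\pm\frac13,0,0)$. At each vertex, the pair $(\beta_{i-1},\alpha_i)$ has one of the two forms
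$$(-x_i,\,1-x_i)\qquad\text{or}\qquad(1-x_i,\,-x_i),\qquad 0\le x_i\le1.$$
Negation exchanges these forms. We may therefore assume that at least two vertices have the first form.

*Three vertices of the first form.* Put $b_i=x_{i+1}-x_i$ and $q_i=|1-x_i-x_{i+1}|$. Then $|b_i|+q_i\le1$ and $\sum b_i=0$. We have
$$c(\alpha_i,\beta_i)=1-b_i^2+\tfrac12(1+b_i-q_i)^2=1+b_i(1-q_i)+\tfrac12\bigl((1-q_i)^2-b_i^2\bigr).$$
The last term is nonnegative, and at most two of the $b_i$ are positive. Hence
$$G\ge3-\sum b_iq_i\ge3-\sum_{b_i>0}b_i(1-b_i)\ge\tfrac52>C+0.005.$$

*Two vertices of the first form.* After cyclic relabelling,
$$\psi=(1-z,\,-x;\ \ 1-x,\,1-y;\ \ -y,\,-z),\qquad x,y,z\in[0,1].$$
The reflection symmetry sends $(x,y,z)$ to $(1-z,1-y,1-x)$, so we may assume $x+z\le1$. Put
$$U=|x-y|,\qquad V=|y-z|,\qquad(\theta_0,\theta_1,\theta_2)=\bigl(x,\ \max(x,y)-1,\ \min(y,z)\bigr).$$
By (1),
$$G=1-(x-z)^2+U(2-U)+V(2-V)+2\sum\theta_i^2.$$
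Let $\Theta=\sum\theta_i$. The identity $3\sum\theta_i^2=\Theta^2+\sum_{i<l}(\theta_i-\theta_l)^2$ gives $G=\frac73+\frac23\Theta^2+W$, where
$$W=\begin{cases}\frac23U(1-U)+2V(1-V+U),&y\le\min(x,z),\\[1mm] \frac23U(1-U)+2V(1-U-V),&x\le y\le z,\\[1mm] \frac23\bigl(U(1-U)+V(1-V)+UV\bigr),&y\ge z.\end{cases}$$
Let $w=\max(x,y,z)-\min(x,y,z)$, so that $w\le U+V$. In every case,
$$G\ge\tfrac73+\tfrac23\Theta^2+\tfrac23(1-w)(U+V), \tag{4}$$
with equality when $U=V=0$.

(a) We may take $t_0=-\frac13$. Then $(x,y,z)=-(t,\,t+u,\,t+u+v)$, so $U=|u|$, $V=|v|$ and $w\le0.12$. Since $|\Theta-(3x-1)|\le2U+V$ and $|3x-1|\le0.18$, we have
$$\tfrac23\Theta^2\ge6(x-\tfrac13)^2-0.24(2U+V).$$
As $\frac23(1-w)>0.58$, inequality (4) proves (a).

(b) By (1), $G$ is at least the sum of the squares of the six phases. That sum is
$$\tfrac32+2\bigl((x-\tfrac12)^2+(y-\tfrac12)^2+(z-\tfrac12)^2\bigr)\ge\tfrac32+w^2.$$
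Hence $w<0.92$, and (4) gives $w\le U+V<0.1$. A second use of (4) gives $w<0.01$ and $|\Theta|<0.09$. The number $(\Theta+1)/3$ lies between the least and the greatest of $x,y,z$. So all three are within $0.04$ of $\frac13$. ∎

## 4. Triangles near the optimum

Define the *score* and the *slack* of a triangle by
$$B(T)=S+\sum_i\bigl(\Phi(\alpha_i)-\Phi(\beta_i)\bigr),\qquad g=\sum_i\bigl(\xi_i-c_n(\alpha_i,\beta_i)\bigr).$$
The score is invariant under all isometries. Adjacent triangles traverse their common side in opposite directions, so their $\Phi$-terms on that side cancel. Each summand of $g$ is nonnegative by Lemma 3. By definition,
$$B(T)=G(\psi)+g+E,\qquad E=S-|\xi|_1+\sum_i r(\alpha_i,\beta_i). \tag{5}$$
If $\xi\in\Delta$, Lemmas 3 and 4 give $|E|\le71a^2$ and $|\eta|_1\le4.2a$.

By (2), the phase vector of any triangle has the form
$$\psi=\Pi(t,u,v)+J\eta,\qquad J\eta=(0,0;\ \eta_1,\eta_1;\ -\eta_0,-\eta_0).$$
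Note that $|J\eta|_1\le2|\eta|_1$.

**Lemma 6.** *Let $|t-t_0|\le0.055$ with $t_0\in Z$. There is a triangle $M(t)$ with this value of $t$, with $u=v=g=0$, and with $|\xi|_1\le3$. It satisfies*
$$|B(M(t))-C-6(t-t_0)^2|\le\epsilon. \tag{6}$$
*Its area is $F_k(h)$, where $h=-L\tan(\sigma at)$, and $k=k_-$ for $t\le0$, $k=k_+$ for $t>0$.*

*Proof.* For $\xi\ge0$ with $|\xi|_1\le3$, form the phase vector $\Pi(t,0,0)+J\eta(\xi)$. It is within $3.6a$ of $\Pi(t,0,0)$. Map $\xi$ to the three values of $c_n$ on its sides.

At $\Pi(t,0,0)$, the three values of $c$ have the sum
$$1+2\bigl(\|t\|^2+\|t+s\|^2+\|t+2s\|^2\bigr)<2.4.$$
By Lemma 3, our map therefore sends the simplex continuously into itself, and Brouwer's theorem gives a fixed point. The corresponding phases satisfy (2), so they define three polygons. These do not overlap, by Lemma 3. This is $M(t)$. Inequality (6) follows from (5) and Proposition 5(a), because $4.3\cdot3.6a+71a^2<\epsilon$.

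On side 0 we have $\lambda=0$ and $\theta=|t|$, so its length is $L/\cos at$. Choose coordinates with $p_0=0$ and $p_1=(L,h)$, and represent $\beta_2$ and $\alpha_1$ in $(-1,1)$.

Let $\nu_0$ be the unit edge normal of the polygon at $p_0$ that is nearest in direction to $p_2-p_0$. Define $\nu_1$ in the same way at $p_1$. Their arguments are
$$-\sigma at+\gamma_0+\sigma a\beta_2=ja,\qquad \pi-\sigma at-\gamma_1+\sigma a\alpha_1=\pi-ka .$$
Here $t$ and $\eta$ cancel. For $s=\frac13$ we have used $j=(n+2\sigma)/3$ and $k=(n-\sigma)/3$. For $s=1$ we have used $j=n/3$ and $k_\pm=n/3\pm1$.

On sides 1 and 2 we have $H=2$. Hence $p_2\cdot\nu_0=2$ and $(p_2-p_1)\cdot\nu_1=2$. It follows that
$$\det(p_1,p_2)\det(\nu_0,\nu_1)=(p_1\cdot\nu_0)(2+p_1\cdot\nu_1)-2\,p_1\cdot\nu_1=4-(2-p_1\cdot\nu_0)(2+p_1\cdot\nu_1).$$
Since $\det(\nu_0,\nu_1)=\sin((j+k)a)$, the area is $F_k(h)$. ∎

Call a triangle *tight* if $\xi\in\Delta$ and, for some $t_0\in Z$ and after a symmetry, each phase is within $0.055$ of the corresponding entry of $\Pi(t_0,0,0)$. After that symmetry, the triangle is in *normal position* and has *parameter* $t=\beta_0$. Side 0 is then called its *base*. It is the only side with $\|\alpha_i-\beta_i\|>\frac12$.

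**Lemma 7.** *If $T$ is tight and in normal position with parameter $t$, then $B(T)\ge B(M(t))$. Equality holds only if $T$ and $M(t)$ have the same side lengths and phases.*

*Proof.* Use primes for the data of $M(t)$. Put $\mu=|u|+|v|$ and $\ell=|\xi-\xi'|_1$. Lemmas 3 and 4 give
$$|J\eta-J\eta'|_1\le1.2a\ell,\qquad|\psi-\psi'|_1\le4\mu+1.2a\ell,\qquad\ell\le g+2.1\,|\psi-\psi'|_1 .$$
Consequently $\ell\le9(\mu+g)$ and $|\psi-\psi'|_1\le5(\mu+g)$.

The numbers $t$, $t+u$, $t+u+v$ are within $0.06$ of $t_0$. So Proposition 5(a) gives
$$G(\Pi(t,u,v))-G(\Pi(t,0,0))\ge0.1\mu.$$

Now add $J\eta'$ to both arguments. On each of sides 1 and 2, this shifts both phases by a common amount $b$, equal to $\eta_1'$ or $-\eta_0'$. These phases stay in an interval that contains no integer and on which $\Phi$ is linear. So the contribution of that side to $G$ changes by exactly $4b\vartheta+2b^2$, where $\vartheta\in(-1,1)$ is its phase nearer to zero. The values of $\vartheta$ for the two arguments differ by at most $\mu$. Since $|\eta'|_1\le1.8a$, we get
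$$G(\Pi(t,u,v)+J\eta')-G(\psi')\ge(0.1-8a)\mu .$$

Replacing $J\eta'$ by $J\eta$ in the first term changes it by at most $4.3\cdot1.2a\ell\le47a(\mu+g)$. Finally,
$$|E-E'|\le5a^2\ell+12a^2|\psi-\psi'|_1\le105a^2(\mu+g).$$
By (5), $B(T)-B(M(t))\ge0.09(\mu+g)$. If $\mu+g=0$, then $\xi=\xi'$ and $\psi=\psi'$. ∎

### The optimal dimer

Take $t_0=0$ if $s=\frac13$, and $t_0=-\frac13$ if $s=1$. For $|t-t_0|\le0.055$, glue $M(t)$ to the mirror image of $M(-t)$ along side 0. The polygons at the common vertices agree, because reflection negates phases. We obtain a convex quadrilateral $Q(t)$ carrying four polygons, which we call a *dimer*.

The $\Phi$-terms cancel on the common side and vanish on the other sides. Hence
$$\operatorname{area}Q(t)=F_{k_-}(h)+F_{k_+}(-h)=2\sqrt3+\kappa\bigl(B(M(t))+B(M(-t))\bigr).$$
By (6), a minimizer $t^*$ on our interval satisfies $12(t^*-t_0)^2\le4\epsilon$. Thus $|t^*-t_0|<0.015$, and $t^*$ is an interior point. The area is a strictly convex quadratic in $h$, so $t^*$ is unique and gives the minimum over all real $h$.

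Therefore $Q^*=Q(t^*)$ has area $A_n$, and
$$A_n=2(\sqrt3+\kappa B^*)\quad\text{with}\quad|B^*-C|\le\epsilon. \tag{7}$$

### The packing $\mathcal D_n$

Let $P_0,P_1$ be the polygons at the ends of the base of $Q^*$, and let $P_2,P_3$ be the other two. The phases show that $P_1$ is a translate of $P_0$, and that $P_2$ and $P_3$ are translates of $-P_0$. Let $\Lambda$ be the lattice generated by the two diagonals of $Q^*$, and put
$$\mathcal D_n=(P_0+\Lambda)\cup(P_2+\Lambda).$$

This family is invariant under the half-turns about the midpoints of the sides of $Q^*$. Its centres are the vertices of the tiling that these half-turns generate from $Q^*$. Cutting the tiles along their bases gives parallel strips of triangles, all with side lengths in $[2,2+2a^2]$.

Polygons at adjacent vertices do not overlap, by construction. Non-adjacent vertices are more than $3>2\sec a$ apart. So $\mathcal D_n$ is a packing. Since $\det\Lambda=2A_n$, its density is $\delta_n$.

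## 5. The cluster inequality

A packing is *saturated* if no polygon can be added to it. Take the Delaunay triangulation of the centres of a saturated packing, resolving ties by a fixed lexicographic rule. Every side has length at least 2. Every circumradius is less than $2\sec a$, since otherwise a polygon could be added at the circumcentre. Hence
$$\operatorname{area}T\ge d_0d_1d_2/8.01. \tag{8}$$

Define the *modified area* $b(T)=\sqrt3+\kappa B(T)$. It differs from the area by bounded transfers between adjacent triangles, and $|b(T)-\operatorname{area}T|\le4\kappa$. The *excess* of a finite set of triangles is $\sum(b(T)-A_n/2)$, which equals $\kappa\sum(B(T)-B^*)$.

**Proposition 8.** *The Delaunay triangles can be partitioned, by a local translation-invariant rule, into connected clusters of at most ten triangles, each with nonnegative excess. A cluster of excess zero is congruent to $Q^*$, together with its polygons.*

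*Proof.* Call a triangle *flat* if it is obtuse and has area less than $1.8$. Call it *rich* if it is neither flat nor tight.

*Step 1: every rich triangle has $B\ge C+0.005-\epsilon$.* If it is obtuse, its area is at least $1.8$, and the claim is immediate.

Suppose it is non-obtuse and $|\xi|_1>7$. Scale $\xi$ down until $|\xi|_1=7$. The triangle stays non-obtuse, and the area of a non-obtuse triangle is monotone in its side lengths. By Lemma 4, $S>6.9$, so $B>2.9$.

Suppose finally that $\xi\in\Delta$. Replacing each $\alpha_i$ by $\alpha_i-\eta_i$ gives an ideal vector at distance at most $4.2a<0.005$ from $\psi$. Since the triangle is not tight, Proposition 5(b) shows that this ideal vector has $G\ge C+0.005$. The claim follows from (5), because $4.3\cdot4.2a+71a^2<\epsilon$.

*Step 2: a flat triangle has area greater than $1.68$, and its neighbour across its longest side has area greater than $2.5$.* The obtuse angle $\gamma$ satisfies $2\sin\gamma<1.8$, so $\gamma>115^\circ$. The longest side therefore has length greater than $3.37$, and (8) gives the first claim.

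By the Delaunay property, the neighbour's angle opposite this side is less than $65^\circ$. By the law of cosines, one of the neighbour's other sides is longer than $3$. Now (8) gives it an area of at least $2\cdot3\cdot3.37/8.01>2.5$. In particular, the neighbour is rich.

*Step 3: the clusters.* Attach each tight triangle to its neighbour across its base. Attach each flat triangle to its neighbour across its longest side. The clusters are the connected components under these attachments.

If a tight triangle attaches to another tight triangle, their common side is the base of both, and the two form a cluster. Every other cluster consists of one rich triangle, at most three triangles attached to it, and at most two tight triangles attached to each flat member.

*Step 4: the excess.* Consider a cluster containing a flat triangle. It has one triangle of area greater than $2.5$ and at most nine others, each of area greater than $1.68$. Since $A_n/2<1.733$, its excess is at least $0.767-9\cdot0.053-40\kappa>0$.

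Next consider a cluster made of one rich triangle and at most three tight ones. By Lemma 7 and (6), each tight triangle has $B\ge C-\epsilon$. By Step 1 and (7), the excess is at least $\kappa(0.005-8\epsilon)>0$.

Finally, consider two tight triangles with a common base. Let $p_1$ be the endpoint of the base whose phase $t$ satisfies $\|t\|<\frac12$, and let $p_0$ be the other endpoint. The triangle to the left of $p_0p_1$ is in normal position with parameter $t$. The mirror image of the other triangle is in normal position with parameter $-t$.

After reflecting the pair if necessary, $t$ lies in the interval on which $Q(t)$ was defined. By Lemma 7, the excess is at least $\operatorname{area}Q(t)-A_n\ge0$. Equality forces the pair to be congruent to $Q(t)$, with $t=t^*$. ∎

## 6. Proofs of the theorems

From now on we also allow $n=5$. For that case we use the following result of Hales and Kusner [4], which is their main inequality (§2.3) together with their bound on cluster size.

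> For a saturated packing of regular pentagons, there are a modified area, obtained by bounded transfers between adjacent Delaunay triangles, and a partition of the triangles into connected clusters of at most four. Both are given by local translation-invariant rules. On each cluster the average modified area is at least $A_5/2$, with equality only for the ice-ray dimer.

Thus Proposition 8 holds for $n=5$, with their modified area and with $Q^*$ the ice-ray dimer.

**Lemma 9.** *If every cluster is congruent to $Q^*$, then the packing is congruent to $\mathcal D_n$.*

*Proof.* Each of the four outer sides of $Q^*$ has the same phase at both ends. Call this the phase of the side. We claim that these four phases are distinct, and that two clusters sharing a side are related by an orientation-preserving isometry.

For $n=5$, the dimer is mirror symmetric and its side phases are approximately $\pm0.35$ and $\pm0.55$. So the claim holds.

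For $n>10^5$, let $\eta$ and $\eta'$ belong to $M(t^*)$ and $M(-t^*)$. The four phases are
$$t^*+s+\eta_1,\qquad t^*-s-\eta_1',\qquad t^*+2s-\eta_0,\qquad t^*-2s+\eta_0'.$$
If $s=\frac13$, then $t^*=0$. The dimer is mirror symmetric and the phases are close to $\pm\frac13$ and $\pm\frac23$. Again the claim holds.

If $s=1$, the first two phases are close to $\frac23$ and the last two are close to $-\frac13$, modulo 2. A mirror image has the negatives of these phases, so it cannot share a side with $Q^*$. It remains to show that $\eta_1+\eta_1'\ne0$ and $\eta_0+\eta_0'\ne0$.

Put $x=|t^*|<0.35$. In both triangles, each entry of $\xi$ is within $0.001$ of the corresponding entry of
$$\bigl(1+2x^2,\ 2(1-x)^2,\ 2x^2\bigr).$$
Side 2 is strictly the shortest, so $\gamma_1<\pi/3$. Also $2\xi_1-\xi_0-\xi_2>0.1$ and $|d_0-d_2|\le a^2$, so
$$d_1^2-(d_0^2+d_2^2-d_0d_2)=a^2(2\xi_1-\xi_0-\xi_2)-\tfrac12(d_0-d_2)^2>0.$$
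Thus $\gamma_0>\pi/3$. Hence $\eta_1,\eta_1'<0$ and $\eta_0,\eta_0'>0$, which proves the claim.

By the claim, the orientation-preserving isometry between two adjacent clusters maps their common side to itself. It is therefore the half-turn about the midpoint of that side. So one cluster determines the whole packing, which is a copy of $\mathcal D_n$. ∎

**The density bound.** Every packing extends to a saturated one, so consider a saturated packing. Let $N(R)$ be the number of centres in the disc of radius $R$.

Clusters have bounded diameter. Counting angles shows that the clusters inside the disc contain $2N(R)+O(R)$ triangles. The transfers cancel except along the boundary. Therefore
$$\pi R^2=A_nN(R)+\sum_{\text{clusters in the disc}}\text{excess}+O(R). \tag{9}$$
All excesses are nonnegative, so the upper density is at most $n\tan a/A_n=\delta_n$.

**Proof of Theorem 2(a).** By the ergodic theorem and the density bound, each ergodic component covers the origin with probability at most $\delta_n$. So almost every component attains $\delta_n$, and we may assume that the random packing is ergodic. It then has density $\delta_n$ almost surely.

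It is almost surely saturated. Otherwise, places where a polygon can be added would occur with positive frequency. Adding polygons at well-separated places of this kind would give a density greater than $\delta_n$.

Suppose clusters of positive excess occur with positive probability. Then clusters whose excess is greater than some fixed positive number occur with positive frequency, which contradicts (9). So almost surely every cluster has excess zero. Proposition 8 and Lemma 9 complete the proof. ∎

**Proof of Theorem 1.** We have proved the density bound, and $\mathcal D_n$ attains it. Given a periodic packing of density $\delta_n$, translate it by a uniformly random vector in a period cell. Theorem 2(a) then shows that it is congruent to $\mathcal D_n$.

By (7), $A_n=2\sqrt3\,(1+Ca^2/6+O(a^3))$. Also $n\tan a=\pi(1+a^2/3+O(a^4))$. The coefficient $\frac13-\frac C6$ equals $-\frac1{54}$ for $C=\frac{19}9$ and $-\frac1{18}$ for $C=\frac73$. This gives the asymptotic formula. ∎

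**Proof of Theorem 2(b).** Suppose the statement fails for some $\rho,\tau$. Then there are packings $\mathcal P_i$ and discs of radii $R_i\to\infty$ in which the covered fraction is at least $\delta_n-o(1)$, while the fraction of non-regular points is at least $\tau$. Translate $\mathcal P_i$ so that a uniformly random point of the $i$th disc moves to the origin.

The space of packings is compact in the topology of local convergence. So a subsequence of these random packings converges in distribution, and the limit is translation invariant. The area covered inside the unit disc is a continuous function of the packing. Together with the density bound, this shows that the limit covers the origin with probability $\delta_n$. By part (a), the limit is almost surely a copy of $\mathcal D_n$.

The packings for which the origin is $(\rho,\tau)$-regular form a neighbourhood of the set of copies of $\mathcal D_n$. The probability of this neighbourhood therefore tends to 1 along the subsequence. But it is at most $1-\tau$, a contradiction. ∎
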